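# The generalization error of lazily trained deep networks: Precise asymptotics and double descent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The test error of a neural network often peaks when the network is just large enough to fit its training data, and falls again as it grows. This double descent curve has been computed for surrogates such as linear regression and random features. For a ReLU network with all layers trained, the test error around the peak has not been determined, even under lazy training and with one hidden layer.

We consider fully connected networks of any fixed depth, with inputs on the $d$-dimensional sphere and widths proportional to $d$. The sample size $n$ is proportional to the total number of parameters $P\asymp d^2$. All layers are trained to convergence by gradient flow in the lazy regime. We determine the limit of the test error for general deterministic targets and a class of activations that includes ReLU. Gradient flow interpolates as soon as $P\ge(1+\varepsilon)n$, and the formula covers the exact interpolator. The ridgeless error diverges at $P/n=1$ and nowhere else. The main step is a Gaussian equivalence theorem for backpropagation.

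## 1 Introduction

Networks that fit their training data exactly can still predict well. Experiments summarize this in the double descent curve: as a model grows, its test error falls, rises to a peak where interpolation becomes possible, and falls again [BHMM19, N+20]. Mei and Montanari [MM22] computed this curve for random features regression, which is a two-layer network with frozen hidden weights.

In an actual network every layer is trained, and nearly all parameters lie in the hidden weight matrices. At width $N$ the peak should therefore occur at $n\asymp N^2$. At that sample size the kernel matrix of the network is far from its infinite-width limit, and the features are products of dependent forward and backward signals. This paper computes the test error in that regime.

Fix a depth $L\ge1$ and widths $N_0=d,N_1,\dots,N_L$. For $x\in\mathbb S^{d-1}(\sqrt d)$ let
$$h^0=x,\qquad z^l=\frac{W^lh^{l-1}}{\sqrt{N_{l-1}}},\qquad h^l=\sigma(z^l),\qquad f(x;\theta)=a_0+\frac{\langle a,h^L\rangle}{\sqrt{N_L}}.$$
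The parameters are $\theta=(W^1,\dots,W^L,a,a_0)\in\mathbb R^P$. At the initialization $\theta_0$ all entries are independent: $W^l_{jk}\sim\mathsf N(0,1)$, the $a_j$ are either all $\mathsf N(0,1)$ or all uniform on $\{\pm1\}$, and $a_0=0$.

We observe $n$ i.i.d. samples with $x_i$ uniform on the sphere and $y_i=f_d(x_i)+\varepsilon_i$. As in [COB19], the predictor is $f_\alpha(x;\theta)=\alpha\,(f(x;\theta)-f(x;\theta_0))$ for a large scale $\alpha$. We run gradient flow from $\theta_0$ on the non-convex objective
$$\frac1{2\alpha^2}\sum_{i=1}^n\big(y_i-f_\alpha(x_i;\theta)\big)^2+\frac\lambda2\|\theta-\theta_0\|^2. \tag{1}$$
If the flow converges to $\hat\theta$, its test error is $R=\mathbb E_x(f_d(x)-f_\alpha(x;\hat\theta))^2$.

**Theorem 1 (ReLU interpolators, formulas omitted).** *Let $\sigma(z)=\sqrt2\max(z,0)$, $\lambda=0$ and $\alpha\ge d^5$. Under Assumptions 2 and 3 below, with $P/d^2\to\psi_1$, $n/d^2\to\psi_2$ and $\psi_1>\psi_2$, the flow converges to an exact interpolator with probability tending to one, and*
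$$R\xrightarrow{\ p\ }F_2^2\,\mathscr B+(F_\star^2+\tau^2)\,\mathscr V+F_\star^2 .$$
*Here $F_2^2$ and $F_\star^2$ are the energies of $f_d$ in degree two and in higher degrees, and $\tau^2$ is the noise variance. The constants $\mathscr B,\mathscr V$ of Definition 2 are finite and diverge as $\psi_1/\psi_2\to1$.*

**Remark 1 (scope).** The condition $\alpha\ge d^5$ puts the network in the lazy regime. The exponent is not optimized, and we make no claim about feature learning. The general theorem also covers every $\lambda>0$, on both sides of the threshold. For $\psi_1<\psi_2$, the limit $\lambda\to0$ is taken after $d\to\infty$.

Section 2 describes consequences of the formula, Section 3 reviews earlier work, and Section 4 fixes notation. Section 5 states the results. Section 6 derives the main theorems from five propositions. The remaining sections contain the proofs, and Appendix A lists the standard results that we use.

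## 2 Results and insights: An informal overview

*The peak is at the raw parameter count.* All but $o(P)$ directions in parameter space are effective, at every depth. With $(1+\varepsilon)n$ parameters, gradient flow fits arbitrary bounded labels exponentially fast. With fewer than $n$, no choice of weights fits generic labels.

*The peak does not need label noise.* The tangent space misses a positive fraction of every quadratic target. The bias therefore diverges along with the variance.

*Only three features of the data matter.* The affine part of the target is learned exactly. The quadratic part is learned in part, and higher degrees act as noise. The limit depends on the labels only through $F_2^2$, $F_\star^2$ and $\tau^2$.

*Large interpolating networks win.* When $n/d^2$ is large and the labels contain both quadratic signal and noise, a sufficiently wide interpolating ReLU network beats every unregularized network below the threshold (Theorem 4).

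*Backpropagation acts as a linear system driven by noise.* For the purpose of computing the risk, each neuron can be replaced by a linear gate that adds Gaussian noise to its forward and backward outputs. The two noises are correlated within a neuron and independent across neurons.

## 3 Related literature

### 3.1 Exact double descent curves

Exact risk formulas are known for linear regression [HMRT22, CM24], random features [MM22, HLM24] and inner-product kernels [GMMM21, X+22]. Misiakiewicz and Saeed [MS24] express the risk of kernel ridge regression through the population spectrum, under concentration assumptions on the eigenfunctions. Deep random features are treated in [SCDL23, BPH23], where only the output layer is trained. Two-layer networks with quadratic activation have been analyzed at $n\asymp d^2$ outside the lazy regime, by reduction to matrix estimation [ETZK25, MBB26].

### 3.2 Tangent kernels of finite networks

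The tangent kernel was introduced in [JGH18]. For $n$ proportional to the width, so that $P\asymp n^2$, its spectrum is known at any depth [FW20], and its test error for two layers [AP20].

The closest works are the following three. Montanari and Zhong [MZ22] asked whether parameter counting gives the interpolation threshold, whether gradient descent attains it, and how the test error behaves above it. They answered these questions for two layers when $P$ exceeds $n$ by a polylogarithmic factor, and observed numerically a transition at $P=n$. Bombari, Amani and Mondelli [BAM22] bounded the smallest kernel eigenvalue of deep smooth networks when $n\log^8n=o(N_{L-1}N_L)$. Benigni and Paquette [BP25] found the limiting kernel spectrum at $n\asymp P$ for two layers, and noted that double descent remained open for multilayer networks. None of these gives the test error at $n\asymp P$.

### 3.3 Technical contribution

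The main step reduces Gaussian equivalence for all $P$ gradient coordinates to the fourth moment of one scalar: the inner product between the nonlinear residuals of the network at two independent inputs. We evaluate it by the Gaussian conditioning method of [Bol14, BM11], applied to backpropagation in [Yan20]. The conditioning errors could be as large as the scalar itself, and we show that they cancel.

A second argument bounds the smallest kernel eigenvalue down to $P=(1+\varepsilon)n$. It shows that the low eigenspace of a slightly larger sample is incoherent, and then deletes samples at random.

The passage from a population spectrum to a risk follows the leave-one-out approach of [BZ08, J+20, MS24], and yields a formula of the familiar shape. We prove it under the weak hypotheses available here. The linearization argument follows [COB19, OS19].

## 4 Notations

Constants $C,c>0$ do not depend on $d$. The norm $\|\cdot\|$ is Euclidean, operator or $L^2$ according to context, $\|\cdot\|_F$ is the Frobenius norm, and $\|\cdot\|_*$ is the nuclear norm. We write $\mathrm{sym}(X)=(X+X^{\sf T})/2$, $\mathrm{Sym}(k)$ for the symmetric $k\times k$ matrices, and $G$ for a standard normal variable. The projection on spherical harmonics of degree $k$ is $\mathsf P_k$.

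An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(d^{-D})$ for every $D$. We write $X=O_\prec(Y)$ if $\|X\|\le d^\varepsilon Y$ w.o.p. for every $\varepsilon>0$, uniformly in all indices.

Consider sequences of random matrices of size $\Theta(d^k)$, where $k\in\{1,2\}$. Let $n_t(X)$ count the singular values of $X$ above $t$.

- $X$ is *tight* if for every $\varepsilon>0$ there is $t$ with $\mathbb P(n_t(X)\le\varepsilon d^k)\to1$.
- $X\simeq Y$ if $n_t(X-Y)/d^k\to0$ in probability for every $t>0$.

A difference whose rank, nuclear norm or squared Frobenius norm is $o(d^k)$ is negligible in this sense. Both $n_{s+t}(X+Y)$ and $n_{st}(XY)$ are at most $n_s(X)+n_t(Y)$. For $k=1$, also $n_{st}(X\otimes Y)\le Cd\,(n_s(X)+n_t(Y))$. Hence sums, products and tensor products preserve tightness, and preserve $\simeq$ on tight sequences. So does $X\mapsto(X+\kappa)^{-1}$ for $X\succeq0$ and $\kappa>0$. Equivalent symmetric matrices have the same limiting spectrum.

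## 5 Main results

**Assumption 1.** The activation $\sigma$ is Lipschitz and not affine. There is a finite set $\mathcal J$ such that $\sigma'$ exists and is Lipschitz on each component of $\mathbb R\setminus\mathcal J$. On $\mathcal J$ we use the right derivative. Moreover $\mathbb E\sigma(G)^2=1$ and $\mu_1:=\mathbb E\sigma'(G)\ne0$. We set $\mu_2=\mathbb E[G\sigma'(G)]$.

After rescaling, this covers ReLU, leaky ReLU, tanh, sigmoid, softplus and GELU.

**Assumption 2.** $N_l/d\to\gamma_l\in(0,\infty)$ and $n/d^2\to\psi_2\in(0,\infty)$. Thus $P/d^2\to\psi_1:=\sum_{l=1}^L\gamma_{l-1}\gamma_l$, with $\gamma_0=1$.

**Assumption 3.** The noise is centered, has variance $\tau^2$, and is independent of the inputs. The functions $f_d$ are deterministic, with $\|\mathsf P_2f_d\|^2\to F_2^2$ and $\|\mathsf P_{>2}f_d\|^2\to F_\star^2$. Also $\sup_d\mathbb Ey_1^4<\infty$.

An *ideal neuron* of layer $l$ consists of independent centered variables $m,Z,b,Y$ with variances $r_{l-1},\,1-r_{l-1},\,\beta_l,\,p_l$. They are Gaussian, except that $b$ has the law of $a_1$ when $l=L$. The neuron receives a forward field $m+Z$ and a backward field $b+Y$, of which $(m,b)$ is the part that does not vary with the input. With $\sigma_l(t)=\mathbb E\sigma(t+Z)$, the variances are given by $r_0=0$, $\beta_L=1$, $p_L=0$ and
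$$r_l=\mathbb E\sigma_l(m)^2,\qquad \beta_{l-1}=\beta_l\,\mathbb E\sigma_l'(m)^2,\qquad \beta_{l-1}+p_{l-1}=(\beta_l+p_l)\,\mathbb E\sigma'(G)^2 .$$
Jensen's inequality gives $r_l<1$, $\beta_{l-1}\ge\mu_1^2\beta_l>0$ and $p_{l-1}>0$.

Define the residuals $\xi,\zeta$, as functions of $(m,Z,b,Y)$, by
$$\begin{aligned}\sigma(m+Z)&=\sigma_l(m)+\sigma_l'(m)Z+\xi,\\ \sigma'(m+Z)(b+Y)&=\sigma_l'(m)b+\sigma_l'(m)Y+\sigma_l''(m)\,bZ+\zeta .\end{aligned}\tag{2}$$
Given $(m,b)$, they are centered and uncorrelated with $(Z,Y)$, by Gaussian integration by parts. Let $S_l(m,b)$ be their $2\times2$ conditional covariance.

**Definition 1 (equivalent linear network).** Take independent standard Gaussian matrices $W^l$ and independent copies $(m^l_j,b^l_j)_{j\le N_l}$ of $(m,b)$. Consider the linear recursion that starts from $\tilde h^0=x$ and $Y^L=0$:
$$\begin{aligned}Z^l&=W^l\tilde h^{l-1}/\sqrt{N_{l-1}},& \tilde h^l&=\sigma_l'(m^l)\odot Z^l+\xi^l,\\ Y^{l-1}&=(W^l)^{\sf T}\tilde\delta^l/\sqrt{N_l},&\tilde\delta^l&=\sigma_l'(m^l)\odot Y^l+\sigma_l''(m^l)\odot b^l\odot Z^l+\zeta^l .\end{aligned}\tag{3}$$
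With $M=d+2\sum_{l\ge1}N_l$, let $U_0$ be the $M\times M$ matrix of the map
$$(x,\xi^1,\dots,\xi^L,\zeta^L,\dots,\zeta^1)\mapsto(x,\tilde h^1,\dots,\tilde h^L,\tilde\delta^L,\dots,\tilde\delta^1).$$
Let $S$ act as the identity on $x$ and as $S_l(m_j^l,b_j^l)$ on each pair $(\xi^l_j,\zeta^l_j)$. Put $U=U_0S^{1/2}$, and let $H_l,D_l$ be the row blocks of $U$ for $\tilde h^{l-1}$ and $\tilde\delta^l$. Define an operator on $\mathrm{Sym}(M)$ by
$$T(X)=\sum_{l=1}^L(A_lXB_l+B_lXA_l),\qquad A_l=\frac d{N_{l-1}}H_l^{\sf T}H_l,\qquad B_l=\frac d{N_l}D_l^{\sf T}D_l .$$
Let $\Pi_0$ project on the upper left corner $\mathrm{Sym}(d)$. The measure $\nu$ on $(0,\infty)$ and the probability measure $\rho$ on $[0,\infty)$ are given by
$$\int g\,d\nu=\lim_{d\to\infty}\frac1{d^2}\mathrm{Tr}\,g(T),\qquad\int g\,d\rho=\lim_{d\to\infty}\frac2{d^2}\mathrm{Tr}\,[\Pi_0\,g(T)],$$
for bounded continuous $g$, with $g(0)=0$ in the first formula.

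**Proposition 1.** *These limits exist in probability and are deterministic. The total mass of $\nu$ is $\psi_1$. Moreover $\rho(\{0\})\ge1-2\psi_1$, and $\rho(\{0\})$ is bounded away from zero when the $\gamma_l$ range over a compact subset of $(0,\infty)$.*

**Definition 2 (formula for the test error).** Let $\lambda>0$, or let $\lambda=0$ and $\psi_1>\psi_2$. Let $\kappa>0$ be the unique solution of
$$\psi_2=\frac\lambda\kappa+\int\frac t{t+\kappa}\,\nu(dt).\tag{4}$$
Set
$$\eta=\frac1{\psi_2}\int\frac{t^2\,\nu(dt)}{(t+\kappa)^2}<1,\qquad\mathscr B=\frac1{1-\eta}\int\frac{\kappa^2\,\rho(dt)}{(t+\kappa)^2},\qquad\mathscr V=\frac\eta{1-\eta},$$
and $\mathscr R=F_2^2\mathscr B+(F_\star^2+\tau^2)\mathscr V+F_\star^2$.

### 5.1 Statement of main results

Let $\phi(x)=\nabla_\theta f(x;\theta_0)$. Let $\Phi\in\mathbb R^{n\times P}$ have rows $\phi_i=\phi(x_i)$, and let $K=\Phi\Phi^{\sf T}$ be the tangent kernel matrix. Tangent ridge regression predicts $\langle\phi(x),u_\lambda\rangle$, where $u_\lambda=\Phi^{\sf T}(K+\lambda)^{-1}y$.

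**Theorem 2.** *Let Assumptions 1–3 hold and $\alpha\ge d^5$. Suppose that $\lambda>0$, or that $\lambda=0$ and $\psi_1>\psi_2$. With probability tending to one, gradient flow on (1) is well defined and converges. Its test error satisfies $R\to\mathscr R$ in probability. The test error of tangent ridge regression has the same limit.*

**Theorem 3 (sharp interpolation threshold).** *Let Assumptions 1 and 2 hold, with $\psi_1>\psi_2$. There is $c>0$ such that, with probability tending to one:*

1. *$K\succeq cI_n$.*
2. *For $\lambda=0$, $\alpha\ge d^5$ and every label vector with $\|y\|\le d\log d$, the flow converges, and its residual at time $t$ has norm at most $e^{-ct}\|y\|$.*

The threshold cannot be lowered. If $P<n$, the attainable label vectors form a locally Lipschitz image of $\mathbb R^P$, which is a null set in $\mathbb R^n$.

### 5.2 Simplifying the asymptotic risk in special cases

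A subscript $0$ denotes the limit $\lambda\downarrow0$.

**Proposition 2 (ridgeless limit).** *If $\psi_1<\psi_2$, then*
$$\mathscr B_0=\frac{\psi_2\,\rho(\{0\})}{\psi_2-\psi_1},\qquad\mathscr V_0=\frac{\psi_1}{\psi_2-\psi_1}.$$
*If $\psi_1>\psi_2$, both are finite, and*
$$\mathscr B_0\ge\frac{\psi_1\,\rho(\{0\})}{\psi_1-\psi_2},\qquad\mathscr V_0\ge\frac{\psi_2}{\psi_1-\psi_2}.$$

**Proposition 3 (one hidden layer).** *Let $L=1$, $a_j=\pm1$ and $\gamma=\gamma_1$. Let $s,s'$ be independent, each with the Marchenko–Pastur law that is the limiting spectrum of $(W^1)^{\sf T}W^1/d$. Put $t_0=(\mathbb E\sigma'(G)^2-\mu_1^2-\mu_2^2)/\gamma$ and $t=t_0+\mu_2^2(s+s')/\gamma$. Then*
$$\nu=\Big(\gamma-\frac12\Big)\delta_{t_0}+\frac12\,\mathbb E\,\delta_t,\qquad\rho=\mathbb E\Big[\frac{t_0}t\,\delta_0+\Big(1-\frac{t_0}t\Big)\delta_t\Big].$$

Up to normalization, this $\nu$ is the population law found in [BP25].

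**Theorem 4 (wide limit and double descent).** *Let $\gamma_1=\dots=\gamma_L=\gamma$.*

*(a) There are constants $t_\star\ge2\mu_1^{4(L-1)}\mu_2^2$ and $\lambda_\star>0$, depending only on $L$, $\sigma$ and the law of $a_1$, such that for every $\lambda\ge0$, as $\gamma\to\infty$,*
$$\mathscr B\to\frac{\kappa^2}{(1-\eta)(t_\star+\kappa)^2},\qquad\mathscr V\to\frac\eta{1-\eta},$$
*where now*
$$\psi_2=\frac{\lambda+\lambda_\star}\kappa+\frac{t_\star}{2(t_\star+\kappa)},\qquad\eta=\frac{t_\star^2}{2\psi_2(t_\star+\kappa)^2}.$$

*(b) Suppose that $\mu_2\ne0$, $F_2^2>0$, $F_\star^2+\tau^2>0$, and that $\psi_2$ is large enough. As a function of $\psi_1$, the ridgeless risk $\mathscr R_0$ starts at $F_2^2+F_\star^2$ and falls below this value at some $\psi_1<\psi_2$. It diverges from both sides at $\psi_1=\psi_2$. As $\psi_1\to\infty$ it tends to a limit strictly smaller than $\inf_{\psi_1<\psi_2}\mathscr R_0$.*

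The constant $\lambda_\star$ is the analogue of the self-induced regularization of [MM22].

## 6 Proof of Theorems 2 and 3

Let $\Sigma=\mathbb E_x\phi\phi^{\sf T}$, and let $\mathbb K$ be the integral operator with kernel $\langle\phi(x),\phi(x')\rangle$. Set
$$\nu_d=\frac1{d^2}\sum_{i=1}^P\delta_{\lambda_i(d^2\Sigma)},\qquad\mathbb M_\kappa=\kappa\,(d^2\mathbb K+\kappa)^{-1}.$$
The first two propositions concern the initialization.

**Proposition 4 (concentration).** *There is a deterministic sequence $\epsilon_d$, with $\epsilon_d=O(d^{-D})$ for every $D$, such that with probability tending to one over $\theta_0$,*
$$\sup_x\|\phi(x)\|\le C,\qquad\sup_{\|B\|\le1}\mathbb P_x\big(|\phi^{\sf T}B\phi-\mathrm{Tr}(B\Sigma)|>d^{-1/10}\big)\le\epsilon_d .\tag{5}$$

**Proposition 5 (population spectrum).** *In probability over $\theta_0$, for every $\kappa>0$,*
$$\nu_d\Rightarrow\nu,\qquad\langle f_d,\mathbb M_\kappa f_d\rangle\to F_2^2\int\frac{\kappa\,\rho(dt)}{t+\kappa}+F_\star^2 .\tag{6}$$

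The next two concern the sample, for a deterministic sequence of initializations.

**Proposition 6 (smallest eigenvalue).** *If (5) holds, $\nu_d\Rightarrow\nu$ and $\psi_1>\psi_2$, then $K\succeq cI_n$ w.o.p.*

**Proposition 7 (tangent regression).** *If (5) and (6) hold and $\lambda$ is as in Theorem 2, then $\|f_d-\langle\phi,u_\lambda\rangle\|^2\to\mathscr R$ in probability.*

The last concerns the dynamics.

**Proposition 8 (linearization).** *Let $\alpha\ge d^5$ and $c>0$. On an event of probability tending to one, which does not depend on the labels, the following holds whenever $\|y\|\le d\log d$. If $\lambda>0$, or if $\lambda=0$ and $K\succeq cI$, the flow converges and $\|f_\alpha(\cdot\,;\hat\theta)-\langle\phi,u_\lambda\rangle\|=o(1)$. In the second case the residual has norm at most $e^{-ct/4}\|y\|$.*

Every subsequence has a further subsequence along which, almost surely, (5) holds eventually and (6) holds for all rational $\kappa$. By monotonicity, (6) then holds for all $\kappa$. Conditioning on the initializations, we can apply Propositions 6 and 7. Together with Proposition 8 this proves Theorems 2 and 3. Theorem 1 follows from these and Propositions 1 and 2. ∎

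## 7 Proof of Proposition 1

**Step 1. Existence.** The functions $\sigma_l',\sigma_l''$ are bounded. The matrix $S_l$ is continuous in $(m,b)$, with norm at most $C(1+b^2)$.

First replace each $b^l_j$ by zero when $|b_j^l|>t$. Then $\|T\|$ is bounded w.o.p. The blocks of $A_l,B_l$ are polynomials in the $W^l/\sqrt d$, their transposes, and bounded diagonal matrices independent of them. By (A4), normalized traces of all such words converge. Up to $O(d)$, both $\mathrm{Tr}\,T^k$ and $\mathrm{Tr}\,\Pi_0T^k$ are finite linear combinations of products of two such traces. So the truncated spectral measures converge.

Undoing the truncation changes $T$ by rank at most $\varepsilon(t)d^2$, where $\varepsilon(t)\to0$. This moves $d^{-2}\mathrm{Tr}(T+\kappa)^{-1}$ and $d^{-2}\mathrm{Tr}\,\Pi_0(T+\kappa)^{-1}$ by at most $\varepsilon(t)/\kappa$. Hence these transforms converge. Since $T$ is tight, so do the measures. By Hölder's inequality, normalized traces of words also converge without truncation.

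**Step 2. The matrix $U^{-1}$ is tight.** The matrix $U_0$ is block triangular with identity diagonal. Its inverse is read off by solving (3) for $\xi^l,\zeta^l$, and is tight.

Next, $S_l(m,b)$ is nonsingular for $b\neq0$. Otherwise, averaging a linear relation between $\xi$ and $\zeta$ over $Y$ shows that $c_1\sigma+c_2\sigma'$ is almost everywhere affine, for some $(c_1,c_2)\ne0$. Then $\sigma$ is a polynomial of degree at most two, or an exponential plus an affine function. Being Lipschitz it is affine, contrary to Assumption 1. As $b\ne0$ almost surely, the law of large numbers shows that $S^{-1/2}$ is tight.

**Step 3. The masses.** Let $c_l=d/\sqrt{N_lN_{l-1}}$. For $w=(w^l)_l$ with $w^l\in\mathbb R^{N_l\times N_{l-1}}$, define
$$Vw=\sqrt2\,\mathrm{sym}\Big(\sum_lc_lD_l^{\sf T}w^lH_l\Big).\tag{7}$$
Then $VV^{\sf T}=T$. For $X\in\mathrm{Sym}(d)$ we have $Vw+X=U^{\sf T}\Theta U$. Here $\Theta$ is symmetric, with $X$ in block $(x,x)$, with $c_lw^l/\sqrt2$ in block $(\tilde\delta^l,\tilde h^{l-1})$, and with zeros outside these blocks and their transposes. All these blocks are distinct, so $\|\Theta\|_F\ge c(\|w\|+\|X\|_F)$.

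By Step 2, $U^{-1}\otimes U^{-1}$ is tight. So for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, with probability tending to one,
$$\|Vw+X\|_F\ge c_\varepsilon(\|w\|+\|X\|_F)$$
on a subspace of pairs $(w,X)$ of codimension at most $\varepsilon d^2$. The constant is locally uniform in the $\gamma_l$.

Take $X=0$. Then $V^{\sf T}V$ has at most $\varepsilon d^2$ eigenvalues below $c_\varepsilon^2$. Its size is $(\psi_1+o(1))d^2$ and its nonzero spectrum is that of $T$. Hence its spectral measure, divided by $d^2$, converges to $\nu$, and $\nu$ has mass $\psi_1$.

Take instead $w=-V^\dagger X$. Then $Vw+X$ is the projection of $X$ on $\ker T$. So the measures converging to $\rho$ have an atom at zero of size at least $c_\varepsilon^2(1-2\varepsilon)$. This atom is also at least $1-2P/d^2$, since $\mathrm{rank}\,T\le P$. Both bounds pass to the limit. ∎

## 8 Proof of Proposition 4

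Backpropagation reads
$$g^L=a,\qquad\delta^l=\sigma'(z^l)\odot g^l,\qquad g^{l-1}=\frac{(W^l)^{\sf T}\delta^l}{\sqrt{N_l}},\qquad\nabla_{W^l}f=\frac{\delta^l(h^{l-1})^{\sf T}}{\sqrt{N_lN_{l-1}}}.\tag{8}$$
The remaining coordinates of $\nabla f$ are $h^L/\sqrt{N_L}$ and $1$. We take these formulas as the definition of $\nabla f$ everywhere.

### 8.1 The key lemma: backpropagation at two inputs

Define a *mean pass*, which depends only on $\theta_0$, by $\bar h^0=0$, $b^L=a$ and
$$m^l=\frac{W^l\bar h^{l-1}}{\sqrt{N_{l-1}}},\qquad\bar h^l=\sigma_l(m^l),\qquad\bar\delta^l=\sigma_l'(m^l)\odot b^l,\qquad b^{l-1}=\frac{(W^l)^{\sf T}\bar\delta^l}{\sqrt{N_l}}.$$
For an input $x$, put $Z^l=z^l-m^l$, $Y^l=g^l-b^l$, $\tilde h^l=h^l-\bar h^l$ and $\tilde\delta^l=\delta^l-\bar\delta^l$. Define $\xi^l,\zeta^l$ entrywise by (2). Then (3) holds exactly.

Let $x,x'$ be independent uniform inputs, with primes marking the second. Form the $N_l\times3$ matrices
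$$\mathbf z^l=[m^l,Z^l,Z'^l],\quad\mathbf g^l=[b^l,Y^l,Y'^l],\quad\mathbf h^l=[\bar h^l,\tilde h^l,\tilde h'^l],\quad\boldsymbol\delta^l=[\bar\delta^l,\tilde\delta^l,\tilde\delta'^l].$$
The $j$th rows of $\mathbf z^l$ and $\mathbf g^l$ form the *state* $\omega^l_j\in\mathbb R^6$. An *ideal state* is an ideal neuron together with an independent copy $(Z',Y')$ of $(Z,Y)$. A circle marks quantities built from ideal states.

**Lemma 1.** *On an extension of the probability space there are ideal states $\omega_{\circ j}^l$ and standard Gaussian matrices $W_\circ^l$, independent of each other and of $(x,x')$, such that $\mathrm{rank}(W^l-W^l_\circ)\le6$ and, w.o.p.,*
$$\mathbf z^l=\mathbf z^l_\circ+\mathbf z_\circ^lE_1^l,\qquad\mathbf g^l=\mathbf g_\circ^l+\mathbf g^l_\circ E_2^l+\mathbf h^lE_3^l .\tag{9}$$
*Here the $E_i^l$ are random $3\times3$ matrices of size $O_\prec(d^{-1/2})$.*

*Proof.* If $r_l=0$, then either $l=0$ or $\mathbb E\sigma(G)=0$. In both cases $\bar h^l$ vanishes identically, and we omit that column, along with the corresponding column $m^{l+1}$.

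We first record what (9) implies for one layer. States differ from ideal states by $O_\prec(d^{-1/2})$. So do the rows of $\mathbf h^l$. So do the rows of $\boldsymbol\delta^l$, except where an ideal preactivation is within $O_\prec(d^{-1/2})$ of $\mathcal J$. There are $O_\prec(\sqrt d)$ such rows, each of size $O_\prec(1)$. Concentration of i.i.d. sums then gives, up to errors $O_\prec(d^{-1/2})$,
$$\frac{(\mathbf h^l)^{\sf T}\mathbf h^l}{N_l}=\mathrm{diag}(r_l,1-r_l,1-r_l),\quad\frac{(\boldsymbol\delta^l)^{\sf T}\boldsymbol\delta^l}{N_l}=\mathrm{diag}(\beta_{l-1},p_{l-1},p_{l-1}),\quad\frac{(\mathbf z_\circ^l)^{\sf T}\boldsymbol\delta^l}{N_l}=0 .\tag{10}$$
The first estimate uses only the first half of (9), and holds for $l=0$ as well. The last holds because $\boldsymbol\delta^l_\circ$ is linear in $\mathbf g_\circ^l$, which is centered and independent of $\mathbf z^l_\circ$. The two diagonal matrices are invertible.

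*Forward pass.* For $l=1,\dots,L$, take a polar decomposition $\mathbf h^{l-1}/\sqrt{N_{l-1}}=O\Lambda$, with $O^{\sf T}O=I$ and $\Lambda\succeq0$. Given the past, $\Gamma=W^lO$ is standard Gaussian, and $\mathbf z^l=\Gamma\Lambda$. Let $\Lambda_\circ$ be the square root of the first matrix in (10) for layer $l-1$, and set $\mathbf z_\circ^l=\Gamma\Lambda_\circ$. By induction $\Lambda-\Lambda_\circ=O_\prec(d^{-1/2})$, which gives the first half of (9). Adding fresh randomness, we can write
$$W^l=\Gamma O^{\sf T}+\widetilde W^l(I-OO^{\sf T}),$$
where the $\widetilde W^l$ are independent standard Gaussian matrices, independent of the forward pass and of $a$.

*Backward pass.* The matrix $\mathbf g^L=[a,0,0]$ is already ideal. For $l=L,\dots,2$, write $\boldsymbol\delta^l/\sqrt{N_l}=O'\Lambda'$ in polar form. It does not depend on $\widetilde W^l$. So $\Gamma'=(\widetilde W^l)^{\sf T}O'$ is standard Gaussian given all vectors constructed so far, and
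$$\mathbf g^{l-1}=\Gamma'\Lambda'+O\Big[\frac{\Gamma^{\sf T}\boldsymbol\delta^l}{\sqrt{N_l}}-O^{\sf T}\Gamma'\Lambda'\Big].$$
The bracket is $O_\prec(1)$, by the last estimate in (10) and because $O^{\sf T}\Gamma'$ is a Gaussian matrix of bounded size. Also $O=\mathbf h^{l-1}\Lambda^{-1}/\sqrt{N_{l-1}}$. Setting $\mathbf g^{l-1}_\circ=\Gamma'\,\mathrm{diag}(\beta_{l-1},p_{l-1},p_{l-1})^{1/2}$ gives the second half of (9).

Finally, let $W^1_\circ=\widetilde W^1$. For $l\ge2$, obtain $W^l_\circ$ from $\widetilde W^l$ by resampling the component $O'O'^{\sf T}\widetilde W^l$. Each of the two modifications of $W^l$ has rank at most three. ∎

We use two consequences.

**(C1)** $\|g^l(x)\|_\infty=O_\prec(1)$, and w.o.p. at most $Cd^{3/4}$ preactivations lie within $d^{-1/4}$ of $\mathcal J$.

**(C2)** Let $e(m,Z,b,Y)$ be polynomially bounded and continuous outside $\{m+Z\in\mathcal J\}$. Its average over the neurons of layer $l$ converges to its ideal expectation in every $L^p$, $p<\infty$.

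For (C2), note that $\omega-\omega_\circ$ is $O_\prec(d^{-1/2})$ and its moments grow at most polynomially in $d$. It therefore tends to zero in every $L^p$.

### 8.2 Concentration of quadratic forms

Call $\theta$ *regular* if $\|a\|$ and all $\|W^l\|$ are at most $C_0\sqrt d$. For large $C_0$, w.o.p. every point within distance one of $\theta_0$ is regular.

**Lemma 2.** *Let $\theta,\theta'$ be regular, let $x,x'$ lie on the sphere, and put $t=\|x-x'\|+\|\theta-\theta'\|$. Let $J$ count the neurons for which the closed interval between the two preactivations meets $\mathcal J$. Then $\|\nabla f\|\le C$, $\|z^l-z'^l\|\le Ct$, $|f(x;\theta)-f(x';\theta')|\le Ct$, and*
$$\|\nabla f(x;\theta)-\nabla f(x';\theta')\|\le Cd^{-1/2}\big(1+\max_l\|g^l(x;\theta)\|_\infty\big)\,(t+\sqrt J).$$

*Proof.* Write $\Delta$ for differences. Induction over the layers gives $\|h^l\|,\|g^l\|,\|\delta^l\|\le C\sqrt d$ and $\|\Delta z^l\|\le Ct$, which proves the first three claims. Next, $\|\Delta\sigma'(z^l)\|\le C(t+\sqrt J)$, $\|\Delta g^L\|\le t$, and
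$$\|\Delta\delta^l\|\le\|g^l\|_\infty\|\Delta\sigma'(z^l)\|+C\|\Delta g^l\|,\qquad\|\Delta g^{l-1}\|\le Ct+C\|\Delta\delta^l\| .$$
Substitute these into (8). ∎

Call $x$ *good* if $\max_l\|g^l(x)\|_\infty\le d^{1/100}$ and the counting bound in (C1) holds. By Markov's inequality, w.o.p. over $\theta_0$ the remaining inputs have superpolynomially small measure.

If $x$ is good and $\|x-x'\|\le d^{1/8}$, then $J\le Cd^{3/4}+\sqrt d\sum_l\|\Delta z^l\|^2\le Cd^{3/4}$. Lemma 2 gives $\|\phi(x)-\phi(x')\|\le Cd^{-1/9}$.

Fix $B$ with $\|B\|\le1$. The sets where $\phi^{\sf T}B\phi$ is at most its median, and at least its median, each have measure at least $1/2$. By (A3), all inputs outside a set of measure $4e^{-cd^{1/4}}$ lie within $d^{1/8}$ of both sets. At good inputs of this kind, $\phi^{\sf T}B\phi$ is within $Cd^{-1/9}$ of its median. Since $\phi^{\sf T}B\phi$ is bounded, its mean is also within $Cd^{-1/9}$ of its median. This proves (5). ∎

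## 9 Proof of Proposition 5

### 9.1 Gaussian equivalence

Let $\chi(x)=(x,\xi^1,\dots,\xi^L,\zeta^L,\dots,\zeta^1)\in\mathbb R^M$ collect the input and the actual residuals. Build $S$ from the actual mean pass, and let $\Pi_s$ project $\mathbb R^M\otimes\mathbb R^M$ on the symmetric tensors.

**Lemma 3.** $\ \Omega:=\mathbb E_x[(\chi\otimes\chi)(\chi\otimes\chi)^{\sf T}]\simeq2(S\otimes S)\Pi_s$.

*Proof.* **Step 1. Polynomial residuals.** Fix $\varepsilon\in(0,1)$. Under the ideal law of layer $l$, expand $(\xi,\zeta)$ in products $p(m,b)P_i(Z)P'_k(Y)$. Here $p$ is a polynomial, and $P_i,P'_k$ are the Hermite polynomials for the laws of $Z,Y$ (with $k=0$ if $l=L$). Only terms with $i+k\ge2$ occur.

Let $\hat\chi_l$ be a finite sum of such terms, within $\varepsilon$ of $(\xi,\zeta)$ in $L^2$. It has the following property:

> $(\ast)$ For every $(m,b)\in\mathbb R^2$, the function $\hat\chi_l$ and all its first partial derivatives have mean zero over $(Z,Y)$.

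Define $\hat\chi(x)$, $\hat S_l$, $\hat S$ and $\hat\Omega$ by using $\hat\chi_l$ in place of $(\xi,\zeta)$, at the actual states. By (C2) and Cauchy–Schwarz,
$$\mathbb E\|\Omega-\hat\Omega\|_*\le\mathbb E\big[\|\chi-\hat\chi\|(\|\chi\|+\|\hat\chi\|)^3\big]\le(C\varepsilon+o(1))d^2,$$
$$\mathbb E\|S\otimes S-\hat S\otimes\hat S\|_*\le\mathbb E\big[\|S-\hat S\|_*(\|S\|_*+\|\hat S\|_*)\big]\le(C\varepsilon+o(1))d^2,$$
with $C$ independent of $\varepsilon$. It therefore suffices to prove the lemma for $\hat\chi$.

**Step 2. The coupling errors cancel.** For a state $\omega$, put $k_l(\omega)=\langle\hat\chi_l(m,Z,b,Y),\hat\chi_l(m,Z',b,Y')\rangle$. We claim that
$$\langle\hat\chi(x),\hat\chi(x')\rangle=\langle x,x'\rangle+\sum_{l,j}k_l(\omega^l_{\circ j})+O_\prec(1).\tag{11}$$

Fix a layer. By (9), coordinate $i$ of $\omega_j-\omega_{\circ j}$ equals $\sum_r\epsilon_{ir}e_r(\omega_{\circ j})+O_\prec(1/d)$. The coefficients $\epsilon_{ir}=O_\prec(d^{-1/2})$ do not depend on $j$. The $e_r$ are the entries of a row of $\mathbf z_\circ,\mathbf g_\circ,\mathbf h_\circ$. Taylor's formula gives
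$$\sum_j\big(k_l(\omega_j)-k_l(\omega_{\circ j})\big)=\sum_{i,r}\epsilon_{ir}\sum_j(e_r\,\partial_ik_l)(\omega_{\circ j})+O_\prec(1).$$
Each $e_r$ involves at most one of the pairs $(Z,Y)$ and $(Z',Y')$. Integrating over the other pair and using $(\ast)$ gives $\mathbb E[e_r\partial_ik_l]=0$. So each inner sum is a sum of centered i.i.d. terms with all moments finite, and is $O_\prec(\sqrt d)$. This proves (11).

**Step 3. A fourth moment identity.** Let $v=1+\sum_l\gamma_l\,\mathbb E\,\mathrm{Tr}\,\hat S_l(m,b)^2$. The main terms on the right of (11) are independent and centered. Their variances sum to $(v+o(1))d$ and their fourth cumulants sum to $O(d)$. The remainder is $O(d^{1/4})$ in every $L^p$. Hence
$$\mathbb E\langle\hat\chi(x),\hat\chi(x')\rangle^4=(3v^2+o(1))d^2.$$
By (C2), both $\hat\chi^{\sf T}\hat S\hat\chi/d$ and $\mathrm{Tr}\,\hat S^2/d$ converge to $v$ in $L^2$, and $\mathbb E\,\mathrm{Tr}\,\hat S^4=O(d)$.

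Let $\mathcal G_{ijkl}=\hat S_{ij}\hat S_{kl}+\hat S_{ik}\hat S_{jl}+\hat S_{il}\hat S_{jk}$. Since $\hat S$ does not depend on the input, expanding the square gives
$$\begin{aligned}\mathbb E\|\hat\Omega-\mathcal G\|_F^2&=\mathbb E\langle\hat\chi(x),\hat\chi(x')\rangle^4-6\,\mathbb E(\hat\chi^{\sf T}\hat S\hat\chi)^2+3\,\mathbb E(\mathrm{Tr}\,\hat S^2)^2+6\,\mathbb E\,\mathrm{Tr}\,\hat S^4\\&=(3-6+3)v^2d^2+o(d^2).\end{aligned}$$
As a matrix, $\mathcal G$ is $2(\hat S\otimes\hat S)\Pi_s$ plus a matrix of rank one. ∎

### 9.2 The spectrum

Build $U_0$ and $U$ from the actual weights and mean pass. By Lemma 1, this $U$ is equivalent to the one built from $W^l_\circ$ and the ideal $(m,b)$. The latter has the law in Definition 1, and we use it to define $V$ and $T$.

Since (3) holds exactly, $U_0\chi$ lists $x$ and all the $\tilde h^l,\tilde\delta^l$. By Lemma 3, the second moment matrix of $U_0\chi\otimes U_0\chi$ is equivalent to $2(U\otimes U)\Pi_s(U\otimes U)^{\sf T}$.

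Let $q(x)=(xx^{\sf T}-I)/\sqrt2$. By (8), the vector $(d\cdot\phi,\ q)$ differs from
$$\big((c_l\,\tilde\delta^l\otimes\tilde h^{l-1})_l,\ x\otimes x/\sqrt2\big)$$
by a vector in a subspace of dimension $O(d)$ that does not depend on $x$. This subspace is spanned by the tensors $\bar\delta^l\otimes\cdot$ and $\cdot\otimes\bar h^{l-1}$, the coordinates of $(a,a_0)$, and the matrix $I$.

Let $V_0$ send $X\in\mathbb R^{d\times d}$ to $\mathrm{sym}(X)\in\mathrm{Sym}(d)\subset\mathrm{Sym}(M)$, and pad $V$ with zeros on $(a,a_0)$. The second moment matrix of $(d\cdot\phi,\ q)$ then satisfies
$$\begin{pmatrix}d^2\Sigma&\Sigma_{\phi q}\\\Sigma_{q\phi}&\Sigma_{qq}\end{pmatrix}\simeq\begin{pmatrix}V^{\sf T}V&V^{\sf T}V_0\\V_0^{\sf T}V&V_0^{\sf T}V_0\end{pmatrix}.$$
With Step 3 of Section 7, this gives $\nu_d\Rightarrow\nu$. Taking Schur complements,
$$\big(\langle q_i,\mathbb M_\kappa q_j\rangle\big)_{i,j}=\Sigma_{qq}-\Sigma_{q\phi}(d^2\Sigma+\kappa)^{-1}\Sigma_{\phi q}\simeq\kappa V_0^{\sf T}(T+\kappa)^{-1}V_0 .$$
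The coordinates of $q$ span the harmonics of degree two, and $\Sigma_{qq}$ is $d/(d+2)$ times a projector. So both sides have norm at most one, and their traces differ by $o(d^2)$ in probability. Therefore
$$\frac2{d^2}\mathrm{Tr}(\mathsf P_2\mathbb M_\kappa)\to\int\frac{\kappa\,\rho(dt)}{t+\kappa}.\tag{12}$$

### 9.3 The target

Write $f_d=f_{\le1}+f_2+f_{>2}$ according to degree, and note that $0\preceq\mathbb M_\kappa\preceq I$.

*Degrees zero and one.* For every $g\in L^2$,
$$\langle g,\mathbb M_\kappa g\rangle=\min_u\big\{\|g-\langle\phi,u\rangle\|^2+\kappa\|u\|^2/d^2\big\}.$$
The coordinate $a_0$ represents constants with $\|u\|=O(1)$. For a linear function $\langle w,x\rangle$, take $u=\beta_0^{-1}\sqrt{d/N_1}\,\bar\delta^1w^{\sf T}$ in the block of $W^1$. Then $\|u\|=O(\sqrt d)$ and
$$\langle\phi(x),u\rangle=\frac{\langle\delta^1(x),\bar\delta^1\rangle}{\beta_0N_1}\,\langle w,x\rangle .$$
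By (C2) the ratio tends to one in $L^4$. Thus $\mathbb M_\kappa^{1/2}f_{\le1}\to0$ in probability.

*Higher degrees.* The law of $W^1$ is rotation invariant. So we may replace $f_d$ by $f_d(O\,\cdot)$, where $O$ is an independent Haar element of $SO(d)$. Since $\mathrm{Tr}(I-\mathbb M_\kappa)\le P$, (A5) gives
$$\mathbb E_O\langle f_{>2},(I-\mathbb M_\kappa)f_{>2}\rangle\le CP/d^3\to0 .$$
Dimension arguments of this type appear in [YS19].

*Degree two.* By (A5) and (12), $\mathbb E_O\langle f_2,\mathbb M_\kappa f_2\rangle\to F_2^2\int\kappa(t+\kappa)^{-1}\rho(dt)$. We have $f_2(x)=x^{\sf T}O^{\sf T}XOx$, with $X$ traceless and $\|X\|_F\le C$. So $\langle f_2,\mathbb M_\kappa f_2\rangle$ is a $C$-Lipschitz function of $O$, and its variance is $O(1/d)$ by (A3).

Cross terms involving $f_{\le1}$ vanish by Cauchy–Schwarz. So does $\langle f_2,\mathbb M_\kappa f_{>2}\rangle=-\langle f_2,(I-\mathbb M_\kappa)f_{>2}\rangle$. This proves (6). ∎

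## 10 Proof of Proposition 6

**Step 1. Whitening.** Since $\nu((0,\infty))=\psi_1>\psi_2$, there are $\varepsilon\in(0,1)$ and $t_0>0$ such that $d^2\Sigma$ has $p\ge(1+3\varepsilon)n$ eigenvalues above $t_0$. Project $\phi$ on the corresponding eigenspace and multiply by $(p\Sigma)^{-1/2}$. This gives $w\in\mathbb R^p$ with $\mathbb Eww^{\sf T}=I/p$.

The map $\phi\mapsto w$ has bounded norm. So $w$ satisfies (5) up to a constant, and it suffices to bound from below the Gram matrix of $w_1,\dots,w_n$.

Draw $n'=\lceil(1+\varepsilon)n\rceil$ samples and let $H$ be their Gram matrix. Fix $\beta\in(0,1/2)$ with $1-n'/p\ge2\beta$. Put $z_0=\beta^2/8$ and $\ell=z_0/4$. Let $k_0$ be the largest integer with $\ell^{-k_0}\le d^{1/20}$, so that $k_0\asymp\log d$.

**Step 2. The low eigenspace is incoherent.** Let $A_i=\sum_{j\ne i}w_jw_j^{\sf T}$. The Schur complement formula for $(H+\ell-z)^{-1}$ gives an identity of power series in $z$:
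$$\sum_{k\ge1}[(H+\ell)^{-k}]_{ii}\,z^k=\frac z{s_i-\sum_{k\ge1}t_{ik}z^k},\tag{13}$$
where
$$s_i=\ell+\ell\,w_i^{\sf T}(A_i+\ell)^{-1}w_i,\qquad t_{ik}=\mathbf 1_{k=1}+w_i^{\sf T}A_i(A_i+\ell)^{-k-1}w_i\ge0 .$$
Let $M_k=\max_i[(H+\ell)^{-k}]_{ii}$. The kernel of $A_i$ has dimension at least $2\beta p$. Also $\|A_i(A_i+\ell)^{-k-1}\|\le\ell^{-k}$, and by interlacing,
$$\mathrm{Tr}\,A_i(A_i+\ell)^{-k-1}\le\mathrm{Tr}(H+\ell)^{-k}\le pM_k .$$
Hence (5) shows that w.o.p., for all $i$ and all $k\le k_0$, we have $s_i\ge\beta$ and $t_{ik}\le2+M_k$.

The coefficient of $z^{k+1}$ in (13) is a polynomial in $1/s_i,t_{i1},\dots,t_{ik}$ with nonnegative coefficients. So the sums $\mathcal S_k=\sum_{j\le k}M_jz_0^j$ satisfy
$$\mathcal S_{k+1}\le\frac{z_0}{\beta-4z_0-\mathcal S_k}$$
whenever the denominator is positive. As $4z_0\le\beta/4$, induction from $\mathcal S_0=0$ gives $\mathcal S_{k_0}\le\beta/4$. In particular $M_{k_0}\le z_0^{-k_0}$. If $\Pi$ is the spectral projector of $H$ on $[0,\ell]$, then
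$$\max_i\Pi_{ii}\le(2\ell)^{k_0}M_{k_0}\le2^{-k_0}\le d^{-c}.$$

**Step 3. Deleting samples.** Put each index in a set $I$ independently with probability $\varepsilon/4$. Then w.o.p. at least $n$ indices lie outside $I$. By (A1) and Step 2, w.o.p.
$$\sum_{i\in I}\Pi e_ie_i^{\sf T}\Pi\succeq\frac\varepsilon8\,\Pi .$$
So every unit vector $v$ supported outside $I$ has $\|\Pi v\|^2\le1-\varepsilon/8$, and hence $v^{\sf T}Hv\ge\ell\varepsilon/8$. Since $I$ is independent of the data, the first $n$ samples outside $I$ are i.i.d. ∎

## 11 Proof of Proposition 7

We may replace $y$ by $y\mathbf 1_{|y|\le\sqrt n}$. This alters the sample with probability $O(1/n)$ and moves $y$ by $o(1)$ in $L^2$. In Steps 1–3, where $\lambda>0$, all quantities are then polynomially bounded, so the complements of overwhelming events can be ignored.

Regard $\mathbb K$ and $\mathbb M_\kappa$ as operators on functions of $(x,y)$. By (6),
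$$\langle y,\mathbb M_\kappa y\rangle\to\Psi(\kappa):=F_2^2\int\frac{\kappa\,\rho(dt)}{t+\kappa}+F_\star^2+\tau^2 .$$
We must show that $\mathcal E=\mathbb E_{x,y}(y-\langle\phi,u_\lambda\rangle)^2$ converges to $\mathscr R+\tau^2$.

Let $Q=(\Phi^{\sf T}\Phi+\lambda)^{-1}$, $u=u_\lambda$ and $v=(K+\lambda)^{-1}y$. A subscript $-i$ means that sample $i$ is left out. Put $e_i=y_i-\langle\phi_i,u_{-i}\rangle$. The rank-one update formulas give
$$s_i:=\frac1{[(K+\lambda)^{-1}]_{ii}}=\lambda+\lambda\phi_i^{\sf T}Q_{-i}\phi_i,\qquad e_i=s_iv_i,\qquad u-u_{-i}=e_iQ\phi_i ,\tag{14}$$
as well as $Q\phi_i=(\lambda/s_i)Q_{-i}\phi_i$. Note that $\lambda\le s_i\le C$ and $\|e\|,\|v\|\le C\|y\|$.

Apply (A1) to the outer products of the vectors $(n\Sigma+\log^2d)^{-1/2}\phi_i$. This gives $n\Sigma\preceq2\Phi^{\sf T}\Phi+\log^2d$ w.o.p. So, with $\Lambda=C\log^2d$, w.o.p.
$$n\Sigma\preceq\Lambda Q^{-1},\qquad n\Sigma\preceq\Lambda Q_{-i}^{-1}\quad\text{for all }i.\tag{15}$$

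**Step 1. The effective regularization.** By (15), $0\le\mathrm{Tr}\,\Sigma(Q_{-i}-Q)\le\Lambda/n$. So (A2) gives $\mathrm{Var}(\mathrm{Tr}\,\Sigma Q)\to0$. With (5), this shows that $\max_i|s_i-\bar s|\to0$ in probability, where $\bar s=\lambda+\lambda\,\mathbb E\,\mathrm{Tr}\,\Sigma Q$.

Let $\bar Q=(\lambda+n\lambda\Sigma/\bar s)^{-1}$ and $B=n\Sigma\bar Q$, so that $0\preceq B\preceq CI$. The resolvent identity gives
$$\mathbb E\,\mathrm{Tr}\,\Sigma(\bar Q-Q)=\mathbb E\Big[\frac\lambda{s_1}\phi_1^{\sf T}BQ_{-1}\phi_1\Big]-\frac\lambda{\bar s}\,\mathbb E\,\mathrm{Tr}(\Sigma BQ)=\frac\lambda{\bar s}\,\mathbb E\,\mathrm{Tr}\,\Sigma B(Q_{-1}-Q)+o(1)=o(1).$$
Thus $\bar s=\lambda+\bar s\,\mathrm{Tr}\,\Sigma(n\Sigma+\bar s)^{-1}+o(1)$. Since $\nu_d\Rightarrow\nu$, every limit point of $\bar s/\psi_2$ solves (4). Hence $\max_i|s_i-\psi_2\kappa|\to0$ in every $L^p$.

**Step 2. The expected risk.** Let $u_*=d^2(d^2\Sigma+\kappa)^{-1}\mathbb E[y\phi]$ and $\bar e=y-\langle\phi,u_*\rangle=\mathbb M_\kappa y$. Then $\|u_*\|\le Cd$ and $\mathbb E[\bar e\phi]=\kappa u_*/d^2$.

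Since $u=\Phi^{\sf T}v$, we have $y^{\sf T}v=\sum_i\bar e_iv_i+\langle u_*,u\rangle$. Put $k=n\kappa/d^2$. By Step 1 and Hölder's inequality we can replace $v_i$ by $e_i/k$, and
$$\frac{\mathbb E\,y^{\sf T}v}n=\frac{\mathbb E[\bar e_1e_1]}k+\frac{\langle u_*,\mathbb Eu\rangle}n+o(1)=\frac{\mathbb E[\bar ey]}k+\frac{\langle u_*,\mathbb E(u-u_{-1})\rangle}n+o(1).$$
By (14), $\mathbb E\|u-u_{-1}\|\le C$. So the expression converges to $\Psi(\kappa)/(\psi_2\kappa)$.

The left side is convex in $\lambda$, with derivative $-\mathbb E\|v\|^2/n$. The derivatives therefore converge too. Equation (4) gives $d\lambda/d\kappa=\psi_2(1-\eta)$. Consequently
$$\mathbb E\,\mathcal E_{-1}=\mathbb Ee_1^2=\frac1n\,\mathbb E\sum_is_i^2v_i^2\ \to\ -(\psi_2\kappa)^2\frac d{d\lambda}\frac{\Psi(\kappa)}{\psi_2\kappa}=\mathscr R+\tau^2 .$$

**Step 3. Concentration of the risk.** Let $\mathcal Y=1+\|y\|^2/n+\max_iy_i^2/\sqrt n$, so that $\mathbb E\mathcal Y^2\le C$. By (15), w.o.p. both $u^{\sf T}\Sigma u$ and $u_{-i}^{\sf T}\Sigma u_{-i}$ are at most $\Lambda\|y\|^2/n$. In particular $\mathcal E\le C\Lambda\mathcal Y$. Applying (5) to the matrix $u_{-i}u_{-i}^{\sf T}$ gives, w.o.p.,
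$$e_i^2\le2y_i^2+2u_{-i}^{\sf T}\Sigma u_{-i}+2d^{-1/10}\|u_{-i}\|^2\le Cnd^{-1/10}\mathcal Y .$$

Let $w=\mathbb E_{x,y}[(y-\langle\phi,u\rangle)\phi]$. By (14),
$$\mathcal E_{-i}-\mathcal E=2e_i\,\phi_i^{\sf T}Qw+e_i^2\,\phi_i^{\sf T}Q\Sigma Q\phi_i .$$
We can write $w=\Sigma^{1/2}w'$ with $\|w'\|^2\le\mathcal E$. So (15) gives $\sum_i(\phi_i^{\sf T}Qw)^2\le w^{\sf T}Qw\le\Lambda\mathcal E/n$, and also $\phi_i^{\sf T}Q\Sigma Q\phi_i\le\Lambda/n$. Therefore, w.o.p.,
$$\sum_i(\mathcal E_{-i}-\mathcal E)^2\le C\max_ie_i^2\,\Big(\frac{\Lambda\mathcal E}n+\frac{\Lambda^2\|e\|^2}{n^2}\Big)\le C\Lambda^2d^{-1/10}\mathcal Y^2 .$$
The expectation of this bound tends to zero. By (A2) and Step 2, $\mathcal E\to\mathscr R+\tau^2$ in probability.

**Step 4. The interpolator.** Let $\psi_1>\psi_2$. Add an independent sample with index $n+1$. By Proposition 6, w.o.p. the enlarged kernel matrix is at least $cI$, and then so is $K$.

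On this event the identity $e_i=s_iv_i$ for the enlarged sample extends to $\lambda=0$. For $\lambda\le1$ we have $|s_i(\lambda)-s_i(0)|\le C\lambda$ and $\|v(\lambda)-v(0)\|\le C\lambda\|y\|$, with $C$ independent of $\lambda$. Thus
$$\sum_{i\le n+1}(e_i(\lambda)-e_i(0))^2\le C\lambda^2\|y\|^2 .$$
The event is symmetric in the samples, and $e_{n+1}(\lambda)-e_{n+1}(0)=\langle\phi_{n+1},u_0-u_\lambda\rangle$. By exchangeability,
$$\mathbb E\big[(u_0-u_\lambda)^{\sf T}\Sigma(u_0-u_\lambda)\,\mathbf 1_{K\succeq cI}\big]\le C\lambda^2+o(1).$$
Here the case in which only the enlarged matrix fails the bound is negligible, because $\|u_0\|,\|u_\lambda\|\le C\|y\|$ when $K\succeq cI$. Since $\mathscr R$ is continuous at $\lambda=0$, letting $\lambda\downarrow0$ completes the proof. ∎

## 12 Proof of Proposition 8

Put $u=\alpha(\theta-\theta_0)$. Let $F(u)\in\mathbb R^n$ list the outputs $f_\alpha(x_i;\theta)$, let $\Phi(u)$ be its Jacobian, and let $r=F(u)-y$. The flow becomes
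$$\dot u=-\Phi(u)^{\sf T}r-\lambda u,\qquad u(0)=0,$$
the gradient flow of $\mathcal L(u)=\frac12\|r\|^2+\frac\lambda2\|u\|^2$. We work in the ball $\|u\|\le d^{1.1}$, where $\|\theta-\theta_0\|\le d^{-3.9}$.

Call an input *safe* if none of its preactivations at $\theta_0$ lies within $d^{-3.5}$ of $\mathcal J$. Given the previous layer, each preactivation is Gaussian, with variance at least $1/2$ w.o.p. So a random input is unsafe with probability $O(d^{-2.5})$. With probability tending to one, all training inputs are safe, unsafe inputs have measure at most $d^{-2.4}$, and all parameters in the ball are regular.

For safe inputs, Lemma 2 applies throughout the ball with $J=0$ and $\|g^l\|_\infty\le C\sqrt d$. Hence $\Phi(u)$ is $(Cd/\alpha)$-Lipschitz there. With $\epsilon=Cd^{-2.9}$,
$$\|\Phi(u)-\Phi\|\le\epsilon,\qquad\|F(u)-\Phi u\|\le\epsilon\|u\| .\tag{16}$$

*The case $\lambda>0$.* Since $\mathcal L$ decreases, $\|r\|\le\|y\|$ and $\|u\|\le\|y\|/\sqrt\lambda$. So the flow stays in the ball. On the whole ball $\|r\|\le Cd^{2.1}$. The Hessian of $\mathcal L$, which exists almost everywhere, is therefore at least $\lambda-Cd^{3.1}/\alpha\ge\lambda/2$. Thus the flow converges to a stationary point $\hat u$, and
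$$(\Phi^{\sf T}\Phi+\lambda)(\hat u-u_\lambda)=-(\Phi(\hat u)-\Phi)^{\sf T}r-\Phi^{\sf T}(F(\hat u)-\Phi\hat u).$$
The matrices $Q$ and $Q\Phi^{\sf T}$ have bounded norm, so (16) gives $\|\hat u-u_\lambda\|\le C\epsilon\|y\|\to0$.

*The case $\lambda=0$.* In the ball $\Phi(u)\Phi(u)^{\sf T}\succeq cI/4$. Hence
$$\frac d{dt}\|r\|=-\frac{\|\dot u\|^2}{\|r\|}\le-\frac{\sqrt c}2\|\dot u\|\le-\frac c4\|r\| .$$
The path has length at most $2\|y\|/\sqrt c$. So it stays in the ball and converges to an interpolator $\hat u$, at the stated rate. By (16), $\|\Phi\hat u-y\|\le\epsilon\|\hat u\|$, and the component of $\hat u$ in $\ker\Phi$ has norm at most $\epsilon\int_0^\infty\|r\|\,dt$. Again $\|\hat u-u_0\|\le C\epsilon\|y\|\to0$.

*Test inputs.* By Lemma 2, $|f_\alpha(x;\hat\theta)-\langle\phi(x),\hat u\rangle|$ is at most $Cd^{-2.8}$ for safe $x$, and at most $Cd^{1.1}$ otherwise. Its squared $L^2$ norm is therefore $O(d^{-0.2})$. Since $\phi$ is bounded, we can replace $\hat u$ by $u_\lambda$. ∎

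## 13 Proof of Propositions 2 and 3 and Theorem 4

### 13.1 Proof of Proposition 2

If $\psi_1<\psi_2$, then (4) gives $\lambda/\kappa\ge\psi_2-\psi_1$, so $\kappa\to0$. By dominated convergence $\eta\to\psi_1/\psi_2$, and the integral in $\mathscr B$ tends to $\rho(\{0\})$.

If $\psi_1>\psi_2$ and $\lambda=0$, then Cauchy–Schwarz in (4) gives $\psi_2^2\le\psi_1\psi_2\eta$. So $\psi_2/\psi_1\le\eta<1$. The integral in $\mathscr B$ is at least $\rho(\{0\})$. ∎

### 13.2 Proof of Proposition 3

Write $W=W^1$. Up to the signs $a_j$, we have $\tilde\delta^1=\mu_2Wx/\sqrt d+\zeta^1$, and each $\zeta_j^1$ has variance $\gamma t_0$. Let $\mathcal Aw=\sqrt{2/d}\;\mathrm{sym}(W^{\sf T}w)$. Replacing $N_1/d$ by its limit, (7) gives
$$V^{\sf T}V=t_0+\frac{\mu_2^2}\gamma\mathcal A^{\sf T}\mathcal A,\qquad\Pi_0V=\frac{\mu_2}{\sqrt\gamma}\,\mathcal A .$$
The operator $\mathcal A\mathcal A^{\sf T}$ sends $X$ to $(W^{\sf T}WX+XW^{\sf T}W)/d$. Its eigenvalues are $s_i+s_j$ for $i\le j$, where the $s_i$ are the eigenvalues of $W^{\sf T}W/d$. This gives $\nu$.

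The compression of $\kappa(T+\kappa)^{-1}=I-V(V^{\sf T}V+\kappa)^{-1}V^{\sf T}$ to $\mathrm{Sym}(d)$ has eigenvalues $(t_0+\kappa)/(t+\kappa)$, with $t=t_0+\mu_2^2(s_i+s_j)/\gamma$. The identity
$$\frac{t_0+\kappa}{t+\kappa}=\frac{t_0}t+\Big(1-\frac{t_0}t\Big)\frac\kappa{t+\kappa}$$
identifies $\rho$. ∎

### 13.3 Proof of Theorem 4

**(a)** Take all widths equal to $N$, with $\gamma\ge1$. Let $E$ project $\mathbb R^M$ on its first $d$ coordinates. Then $A_1=E$.

The matrix $W^1$ enters the outputs of (3) only through $Z^1$. So each $D_l$, and each $H_l$ with $l\ge2$, has the form $[R_0W^1/\sqrt d,\ R_1]$. Here $(R_0,R_1)$ is independent of $W^1$, and its law depends on $N$ but not on $d$. The corresponding matrix $A_l$ or $B_l$ has blocks
$$\frac{(W^1)^{\sf T}R_0^{\sf T}R_0W^1}N,\qquad\frac{\sqrt d\,(W^1)^{\sf T}R_0^{\sf T}R_1}N,\qquad\frac{d\,R_1^{\sf T}R_1}N .$$
By Section 7, $\|R_i\|_F^2/N$ and $\|R_i^{\sf T}R_j\|_F^2/N$ converge to constants that do not depend on $\gamma$. Call the limit of $\|R_0\|_F^2/N$ either $\mathsf a_l$ or $\mathsf b_l$, and put $\mathsf a_1=1$. Computing second moments over $W^1$ gives
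$$\lim\frac1d\|A_l-\mathsf a_lE\|_F^2\le\frac C\gamma,\qquad\lim\frac1d\|B_l-\mathsf b_lE\|_F^2\le\frac C\gamma,$$
with $C$ independent of $\gamma$. With $t_\star=2\sum_l\mathsf a_l\mathsf b_l$, it follows that
$$\lim d^{-2}\|T-t_\star\Pi_0\|_F^2\le C/\gamma .\tag{17}$$

For $H_L$ and $D_L$, the matrix $R_0$ is a product of independent factors. Therefore $\mathsf a_L=\prod_{l<L}\mathbb E\sigma_l'(m)^2\ge\mu_1^{2(L-1)}$ and $\mathsf b_L=\mathsf a_L\,\mathbb E\sigma_L''(m)^2\ge\mathsf a_L\mu_2^2$. This gives the bound on $t_\star$.

The normalized traces of $A_l$ and $B_l$ have limits that do not depend on $\gamma$, and these are at least $\mathsf a_l$ and $\mathsf b_l$. For $B_1$ the inequality is strict, because its $R_1$ consists of rows of the lower right block of $U$, which has a tight inverse. As $\mathrm{Tr}\,T^2=O(d^2)$, we get $\int t\,d\nu=t_\star/2+\lambda_\star$, with $\lambda_\star>0$ independent of $\gamma$.

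By (17), $\rho\Rightarrow\delta_{t_\star}$ as $\gamma\to\infty$. The functions $g(t)=t/\sqrt{t+\kappa}$ and $g(t)=t/(t+\kappa)$ are Lipschitz and vanish at zero. For both, (17) and the Hoffman–Wielandt inequality give $\int g^2d\nu\to g(t_\star)^2/2$. Hence
$$\int\frac{t\,\nu(dt)}{t+\kappa}=\frac1\kappa\int\Big(t-\frac{t^2}{t+\kappa}\Big)\nu(dt)\to\frac{\lambda_\star}\kappa+\frac{t_\star}{2(t_\star+\kappa)} .$$
All integrals in Definition 2 are monotone in $\kappa$. So $\kappa,\eta,\mathscr B,\mathscr V$ converge as claimed.

**(b)** Put $\bar\tau^2=F_\star^2+\tau^2$. The starting value and the divergence follow from Propositions 1 and 2.

Since $t_\star>0$, we have $\rho(\{0\})<1$ for some fixed $\gamma$. For this $\gamma$ and large $\psi_2$, Proposition 2 gives $\mathscr R_0<F_2^2+F_\star^2$.

In the wide limit with $\lambda=0$, as $\psi_2\to\infty$, part (a) gives $\kappa=O(1/\psi_2)$ and
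$$\mathscr R_0-F_\star^2=(1+o(1))\frac{\bar\tau^2}{2\psi_2}.$$
For $\psi_1<\psi_2$, Proposition 2 gives $\mathscr R_0-F_\star^2\ge F_2^2\rho(\{0\})+\bar\tau^2\psi_1/\psi_2$. If $\psi_1\ge1$, this is at least $\bar\tau^2/\psi_2$. If $\psi_1\le1$, it is at least a positive constant, by Proposition 1. For large $\psi_2$, both bounds exceed the wide limit. ∎

## References

[AGZ10] G. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices*. Cambridge University Press, 2010.

[AP20] B. Adlam, J. Pennington. The neural tangent kernel in high dimensions: Triple descent and a multi-scale theory of generalization. ICML, 2020.

[BAM22] S. Bombari, M. H. Amani, M. Mondelli. Memorization and optimization in deep neural networks with minimum over-parameterization. NeurIPS, 2022.

[BHMM19] M. Belkin, D. Hsu, S. Ma, S. Mandal. Reconciling modern machine-learning practice and the classical bias–variance trade-off. *PNAS* 116, 2019.

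[BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[BM11] M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory* 57, 2011.

[Bol14] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325, 2014.

[BP25] L. Benigni, E. Paquette. Eigenvalue distribution of the neural tangent kernel in the quadratic scaling. arXiv:2508.20036.

[BPH23] D. Bosch, A. Panahi, B. Hassibi. Precise asymptotic analysis of deep random feature models. arXiv:2302.06210.

[BZ08] Z. Bai, W. Zhou. Large sample covariance matrices without independence structures in columns. *Statist. Sinica* 18, 2008.

[CM24] C. Cheng, A. Montanari. Dimension free ridge regression. *Ann. Statist.* 52, 2024.

[COB19] L. Chizat, E. Oyallon, F. Bach. On lazy training in differentiable programming. NeurIPS, 2019.

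[ETZK25] V. Erba, E. Troiani, L. Zdeborová, F. Krzakala. The nuclear route: Sharp asymptotics of ERM in overparameterized quadratic networks. arXiv:2505.17958.

[FW20] Z. Fan, Z. Wang. Spectra of the conjugate kernel and neural tangent kernel for linear-width neural networks. NeurIPS, 2020.

[GMMM21] B. Ghorbani, S. Mei, T. Misiakiewicz, A. Montanari. Linearized two-layers neural networks in high dimension. *Ann. Statist.* 49, 2021.

[HLM24] H. Hu, Y. M. Lu, T. Misiakiewicz. Asymptotics of random feature regression beyond the linear scaling regime. arXiv:2403.08160.

[HMRT22] T. Hastie, A. Montanari, S. Rosset, R. Tibshirani. Surprises in high-dimensional ridgeless least squares interpolation. *Ann. Statist.* 50, 2022.

[JGH18] A. Jacot, F. Gabriel, C. Hongler. Neural tangent kernel: Convergence and generalization in neural networks. NeurIPS, 2018.

[J+20] A. Jacot, B. Şimşek, F. Spadaro, C. Hongler, F. Gabriel. Kernel alignment risk estimator: Risk prediction from training data. NeurIPS, 2020.

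[MBB26] S. Martin, G. Biroli, F. Bach. High-dimensional analysis of gradient flow for extensive-width quadratic neural networks. arXiv:2601.10483.

[MM22] S. Mei, A. Montanari. The generalization error of random features regression: Precise asymptotics and the double descent curve. *Comm. Pure Appl. Math.* 75, 2022. arXiv:1908.05355.

[MS24] T. Misiakiewicz, B. Saeed. A non-asymptotic theory of kernel ridge regression: Deterministic equivalents, test error, and GCV estimator. arXiv:2403.08938.

[MZ22] A. Montanari, Y. Zhong. The interpolation phase transition in neural networks: Memorization and generalization under lazy training. *Ann. Statist.* 50, 2022.

[N+20] P. Nakkiran, G. Kaplun, Y. Bansal, T. Yang, B. Barak, I. Sutskever. Deep double descent: Where bigger models and more data hurt. ICLR, 2020.

[OS19] S. Oymak, M. Soltanolkotabi. Overparameterized nonlinear learning: Gradient descent takes the shortest path? ICML, 2019.

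[SCDL23] D. Schröder, H. Cui, D. Dmitriev, B. Loureiro. Deterministic equivalent and error universality of deep random features learning. ICML, 2023.

[Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12, 2012.

[X+22] L. Xiao, H. Hu, T. Misiakiewicz, Y. M. Lu, J. Pennington. Precise learning curves and higher-order scaling limits for dot product kernel regression. NeurIPS, 2022.

[Yan20] G. Yang. Tensor programs III: Neural matrix laws. arXiv:2009.10685.

[YS19] G. Yehudai, O. Shamir. On the power and limitations of random features for understanding neural networks. NeurIPS, 2019.

## Appendix A: Technical background

**(A1) Matrix Bernstein inequality** [Tro12, Theorem 1.4]. Let $X_i\succeq0$ be independent $p\times p$ matrices with $\|X_i\|\le\delta$ and $\|\sum_i\mathbb EX_i\|\le1$. Then $\mathbb P(\|\sum_i(X_i-\mathbb EX_i)\|\ge1/2)\le2p\,e^{-c/\delta}$, for an absolute constant $c>0$.

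**(A2) Efron–Stein inequality** [BLM13, Theorem 3.1]. Let $X$ be a square-integrable function of independent variables, and let $X_{-i}$ be any function of all but the $i$th. Then $\mathrm{Var}\,X\le\sum_i\mathbb E(X-X_{-i})^2$.

**(A3) Concentration of measure** [BLM13, Chapter 7; AGZ10, Section 4.4]. If a subset of $\mathbb S^{d-1}(\sqrt d)$ has measure at least $1/2$, its $t$-neighborhood has measure at least $1-2e^{-ct^2}$. A function on $SO(d)$ that is $1$-Lipschitz in Frobenius norm has variance at most $C/d$ under Haar measure.

**(A4) Asymptotic freeness** [AGZ10, Theorem 5.4.5]. Take independent normalized Gaussian Wigner matrices, and uniformly bounded diagonal matrices that are independent of them and have a deterministic limiting joint distribution. The normalized trace of every word in these matrices converges in probability to a constant. Rectangular Gaussian matrices are covered, since they are off-diagonal blocks of Wigner matrices cut out by diagonal projectors.

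**(A5) Spherical harmonics.** For $d\ge3$, the harmonics of different degrees are inequivalent, absolutely irreducible representations of $SO(d)$. Their dimensions $B(d,k)$ are nondecreasing in $k$, with $B(d,k)\sim d^k/k!$ for fixed $k$. By Schur orthogonality, for Haar $O$, every $g\in L^2$ and every bounded operator $\mathbb A$,
$$\mathbb E_O\langle g(O\,\cdot),\mathbb A\,g(O\,\cdot)\rangle=\sum_{k\ge0}\frac{\|\mathsf P_kg\|^2}{B(d,k)}\,\mathrm{Tr}(\mathsf P_k\mathbb A).$$
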